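\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ptr}{ptr}
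\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\cost}{cost}

\title[Rationality of finite-index subalgebras]{On rationality of finite-index vertex operator subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a conformal subalgebra $V$ of a strongly rational vertex operator algebra $A$ is strongly rational if and only if $V$ is simple and $A$ is $C_1$-cofinite as a $V$-module. This removes both the $C_2$-cofiniteness of $V$ and the non-vanishing of the index from the hypotheses of McRae's rationality criterion. The first is removed by a lying-over theorem for associated varieties, which needs no group action. The second is removed by extending the Larson--Radford theorem on cosemisimple Hopf algebras to pivotal finite tensor categories.
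\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A vertex operator algebra is \emph{strongly rational} if it is simple, self-contragredient, of positive energy (CFT type), $C_2$-cofinite, and rational. Many constructions produce a conformal inclusion $V\subseteq A$ in which one of the two algebras is known to be strongly rational, and one would like to conclude that the other is too. Passing from $V$ up to $A$ is now understood. This paper is about passing from $A$ down to $V$.

Our starting point is McRae's criterion \cite[Theorems 1.1(2) and 1.2(2)]{McR1}. It says that a conformal subalgebra $V$ of a strongly rational $A$ is strongly rational under four hypotheses:
\begin{enumerate}
\item[(a)] $V$ is a direct summand of the $V$-module $A$.
\item[(b)] $V$ is $C_2$-cofinite.
\item[(c)] The category $\cC$ of grading-restricted generalized $V$-modules is rigid.
\item[(d)] The index $\dim_\cC A$ is non-zero.
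\end{enumerate}
Hypothesis (c) has since been shown to follow from (a) and (b) \cite{McR3}. Creutzig, McRae, Shimizu, and Yadav \cite{CMSY} removed the index condition from the corresponding theorem for extensions, but their argument starts from the semisimplicity of $\cC$, which here is the conclusion.

More is known when $V=A^G$ for a finite group $G$. Then (d) is automatic, and (b) was proved by Miyamoto \cite{Mi} for solvable $G$ and recently by Riesen \cite{Ri} for all $G$. Gu and Sun \cite{GS} also derived (b) for $V=A^G$ from the assumption that $A$ is \emph{$C_1$-cofinite over $V$}, meaning that
\[
C_1^V(A)=\mathrm{span}\{v_{-1}a\mid v\in V,\ \wt v>0,\ a\in A\}
\]
has finite codimension in $A$. We take this condition as our notion of finite index. For a general subalgebra, we show that it can replace all three of (b), (c), and (d):

\begin{theo}\label{thm:main}
Let $A$ be a strongly rational vertex operator algebra and $V\subseteq A$ a vertex operator subalgebra with the same conformal vector. The following are equivalent:
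\begin{enumerate}
\item $V$ is strongly rational.
\item $V$ is simple and $A$ is $C_1$-cofinite over $V$.
\item $V$ is a $V$-module direct summand of $A$ and $A$ is $C_1$-cofinite over $V$.
\end{enumerate}
When these conditions hold, $\dim_\cC A\neq0$.
\end{theo}

The proof has two independent parts. The first concerns Zhu's algebra $R_V=V/C_2(V)$ and the associated variety $X_V$, its maximal spectrum. It assumes neither simplicity nor rationality.

\begin{theo}\label{thm:variety}
Let $V\subseteq A$ be a conformal inclusion of positive-energy vertex operator algebras such that $V$ is a $V$-module direct summand of $A$ and $A$ is $C_1$-cofinite over $V$. If $A$ is strongly finitely generated, then so is $V$, and the natural morphism $X_A\to X_V$ is finite and surjective. In particular, if $A$ is $C_2$-cofinite, then so is $V$.
\end{theo}

The closest earlier results are Riesen's isomorphism $X_{A^G}\cong X_A/G$ for simple $A$, which needs no $C_1$-cofiniteness assumption, and the theorem of Gu and Sun. Both proofs use the group. We use instead the correlation functions of $A$ attached to a point of $X_V$. They satisfy differential equations of the kind found by Huang \cite{Hu}, and they may grow exponentially. We suppress this growth by inserting fields at all points of a large grid. The mechanism resembles the classical theorems, going back to P\'olya, on entire functions that are bounded on a lattice.

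The second part is categorical. Here a modular tensor category is a non-degenerate finite ribbon category, not assumed semisimple.

\begin{theo}\label{thm:cat}
Let $\cC$ be a modular tensor category over $\CC$, and let $A$ be a simple commutative algebra in $\cC$ with trivial twist whose unit $\vac\to A$ has a left inverse. If the category $\cC_A^0$ of local $A$-modules is semisimple, then so is $\cC$.
\end{theo}

The proof in \cite{McR1} divides by the index to project onto local modules, so it is unavailable here. In fact Theorem \ref{thm:cat} is false in positive characteristic. We deduce it from a categorical form of the Larson--Radford theorem \cite{LR} that finite-dimensional cosemisimple Hopf algebras over $\CC$ are semisimple.

The paper is arranged as follows. Section \ref{sec:LR} proves the categorical Larson--Radford theorem, and Section \ref{sec:comm} derives Theorem \ref{thm:cat}. Section \ref{sec:var} proves Theorem \ref{thm:variety}, using an estimate established in Appendix \ref{app}. Section \ref{sec:app} proves Theorem \ref{thm:main}, applies it to cosets, and says what remains open.

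\section{Adjoint algebras of pivotal finite tensor categories}\label{sec:LR}

Let $\cD$ be a pivotal finite tensor category over $\CC$, as in \cite{EGNO}. Its projective objects coincide with its injective objects and form a tensor ideal. We suppress the associativity and pivotal isomorphisms, so that $X^{**}=X$, and write $\ev_X:X^*\otimes X\to\vac$ and $\coev_X:\vac\to X\otimes X^*$. The right partial trace of $g:U\otimes X\to W\otimes X$ is
\[
\ptr_X(g)=(\Id_W\otimes\ev_{X^*})(g\otimes\Id_{X^*})(\Id_U\otimes\coev_X),
\]
and $\dim X=\ptr_X(\Id_X)$. We write $\Gr$ for complexified Grothendieck rings.

Let $\cZ$ be the Drinfeld center of $\cD$, with braiding $\cR$. We view its objects and morphisms in $\cD$, and call a morphism \emph{central} if it belongs to $\cZ$. The \emph{adjoint algebra} $L\in\cZ$ is the image of $\vac$ under the right adjoint of the forgetful functor. So there is a $\cD$-morphism $m:L\to\vac$ such that $f\mapsto mf$ is a bijection $\Hom_\cZ(Z,L)\to\Hom_\cD(Z,\vac)$ for all $Z\in\cZ$. The unit $\iota$ and multiplication $\mu$ of $L$ are the central morphisms with $m\iota=\Id_\vac$ and $m\mu=m\otimes m$.

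Let $\sigma_X:L\otimes X\to X\otimes L$ be the half-braiding, and set $a_X=(\Id_X\otimes m)\sigma_X$. Then
\begin{equation}\label{eq:a}
\begin{gathered}
a_{X\otimes Y}=(\Id_X\otimes a_Y)(\sigma_X\otimes\Id_Y),\\
a_X(\Id_L\otimes a_X)=a_X(\mu\otimes\Id_X),\qquad a_X(\iota\otimes\Id_X)=\Id_X.
\end{gathered}
\end{equation}
The main result of this section is:

\begin{theo}\label{thm:LR}
If there is a central morphism $\varepsilon:L\to\vac$ with $\varepsilon\iota=\Id_\vac$, then $\cD$ is semisimple.
\end{theo}

For modules over a Hopf algebra $H$, such an $\varepsilon$ is an adjoint-invariant integral on $H$ with $\varepsilon(1)=1$, which explains the relation with \cite{LR}. We fix $\varepsilon$ for the rest of the section and use the following known results.

\begin{enumerate}
\item[(F1)] $\cZ$ is a pivotal, factorizable, unimodular finite tensor category, and its projective objects are projective in $\cD$ \cite{EGNO}.
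\item[(F2)] For $T\in\cD$, every natural transformation $T\otimes X\to X$ equals $a_X(k\otimes\Id_X)$ for a unique $\cD$-morphism $k:T\to L$. That is, $L=\int_X X\otimes X^*$; see \cite{Sh2}.
\item[(F3)] Since $\Hom_\cZ(L,\vac)\neq0$, the category $\cD$ is unimodular, $\Hom_\cZ(L,\vac)=\CC\varepsilon$, and the pairing $\varepsilon\mu$ is non-degenerate \cite{Sh1}.
\item[(F4)] A unimodular pivotal finite tensor category has a non-degenerate right modified trace \cite{GKP}. This is a cyclic family of linear forms $t:\End(Q)\to\CC$, for $Q$ projective, with $t(g)=t(\ptr_X g)$ for $g\in\End(Q\otimes X)$, such that $(y,x)\mapsto t(yx)$ is a perfect pairing $\Hom(X,Q)\times\Hom(Q,X)\to\CC$ for every $X$.
\item[(F5)] Define $\chi_Y\in\End_\cZ(L)$ by $m\chi_Y=\ptr_Y(a_Y)$. Then $[Y]\mapsto\chi_Y$ is an algebra homomorphism $\Gr(\cD)\to\End_\cZ(L)$ \cite{Sh2}.
\item[(F6)] For $M,P\in\cZ$ and $f\in\End_\cZ(M)$, let
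\[
h(M,f)_P=\ptr_M\big(\cR_{M,P}\cR_{P,M}(\Id_P\otimes f)\big).
\]
Since $\cZ$ is factorizable, $[M]\mapsto h(M,\Id_M)$ is an injective algebra homomorphism $\Gr(\cZ)\to\End(\Id_\cZ)$ \cite{Sh2,GR}.
\end{enumerate}

Let $t$ and $\tau$ be modified traces on $\cD$ and $\cZ$, and abbreviate $t(\Id_Q)$ to $t(Q)$, and likewise for $\tau$. Let $b:\vac\to L\otimes L$ be the central copairing for $\varepsilon\mu$. As in any Frobenius algebra,
\[
\Delta:=(\mu\otimes\Id)(\Id\otimes b)=(\Id\otimes\mu)(b\otimes\Id),\qquad(\varepsilon\otimes\Id)\Delta=\Id_L,\qquad(\Id\otimes\varepsilon)b=\iota.
\]
Hence the $\cD$-morphism $w=(m\otimes\Id_L)b:\vac\to L$ satisfies
\begin{equation}\label{eq:w}
wm=(m\otimes\Id_L)\Delta=\mu(w\otimes\Id_L),\qquad\varepsilon w=\Id_\vac.
\end{equation}
For $f\in\End_\cZ(L)$, define a natural endomorphism of $\Id_\cD$ by $\pi_X^f=a_X(fw\otimes\Id_X)$, and put $\pi=\pi^{\Id}$. This $\pi$ is an unnormalized version of the projection used in \cite{KO,McR1}. By \eqref{eq:a} and \eqref{eq:w},
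\begin{equation}\label{eq:pi}
\pi_X^{\iota\varepsilon}=\Id_X,\qquad\ptr_Y(\pi_{X\otimes Y})=\pi_X^{\chi_Y}.
\end{equation}

Our plan is to show that $\iota\varepsilon$ is a linear combination of the $\chi_Y$. We first need an object that detects Frobenius--Perron dimensions. The following argument is essentially due to Gainutdinov and Runkel \cite{GR}.

\begin{lemma}\label{lem:S}
There is a simple projective $S\in\cZ$ such that $\tau(S)\neq0$ and $h(M,\Id_M)_S=\FPdim(M)\Id_S$ for all $M\in\cZ$.
\end{lemma}
\begin{proof}
By (F6), the character $\FPdim$ of $\Gr(\cZ)$ extends to a character of the finite-dimensional commutative algebra $\End(\Id_\cZ)$. An element of this algebra that vanishes on all simple objects is nilpotent, so the extension is evaluation on some simple $S$. For $M\neq0$ projective, $\FPdim(M)\Id_S$ factors through $S\otimes M\otimes M^*$. So $S$ is projective, and $\tau(S)\neq0$ by non-degeneracy.
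\end{proof}

\begin{lemma}\label{lem:traces}
We can normalize $t$ so that $t(P)=\tau(P)$ and $t(\pi_P^f)=\tau(h(L,f)_P)$ for all projective $P\in\cZ$ and all $f\in\End_\cZ(L)$.
\end{lemma}
\begin{proof}
Let $x:P\to\vac$ be central. By non-degeneracy of $\tau$, there is a unique central $\Phi_P(x):L\otimes P\to\vac$ with
\[
t\big((m\otimes\Id_P)zx\big)=\tau\big(z\,\Phi_P(x)\big)\quad\text{for all central }z:\vac\to L\otimes P.
\]
Cyclicity shows that $\Phi_P$ is natural in $P$. Applying this to a projective presentation of $\vac$ gives a central $\varepsilon':L\to\vac$ with $\Phi_P(x)=\varepsilon'\otimes x$ for all $P$ and $x$. Thus the right side above equals $\tau((\varepsilon'\otimes\Id_P)zx)$.

Given a central $u:P\to L\otimes P$, apply this identity to $P\otimes P^*$, with $x=\ev_{P^*}$ and $z=(u\otimes\Id)\coev_P$. Taking partial traces over $P^*$ yields
\begin{equation}\label{eq:compare}
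t\big((m\otimes\Id_P)u\big)=\tau\big((\varepsilon'\otimes\Id_P)u\big).
\end{equation}
By adjunction, every element of $\End_\cD(P)$ has the form $(m\otimes\Id_P)u$. So $\varepsilon'\neq0$, and by (F3) we may rescale $t$ to make $\varepsilon'=\varepsilon$. Taking $u=\iota\otimes\Id_P$ gives $t(P)=\tau(P)$.

Naturality of the half-braiding of $P$ gives $\Id_P\otimes m=(m\otimes\Id_P)\cR_{P,L}$. Hence $\pi_P^f=(m\otimes\Id_P)g(w\otimes\Id_P)$ for the central morphism $g=\cR_{P,L}\cR_{L,P}(f\otimes\Id_P)$. By cyclicity, \eqref{eq:w}, and \eqref{eq:compare} for the projective object $L\otimes P$,
\[
t(\pi_P^f)=t\big(g(wm\otimes\Id_P)\big)=t\big((m\otimes\Id_{L\otimes P})(\Id_L\otimes g)(\Delta\otimes\Id_P)\big)=\tau(g).
\]
Finally, $\tau(g)=\tau(\cR_{L,P}\cR_{P,L}(\Id_P\otimes f))=\tau(h(L,f)_P)$.
\end{proof}

Let $Y_j$ be the simple objects of $\cD$ and $P_j$ their projective covers. Set $G=\bigoplus_jP_j$ and $\Lambda=\End(G)$, and let $p_j\in\Lambda$ be the projection onto $P_j$.

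\begin{lemma}\label{lem:decomp}
For projective $Q\in\cD$, there is an isomorphism $Q\otimes G\cong\bigoplus_j\Lambda p_j\otimes_\CC(Q\otimes Y_j)$ commuting with the left actions of $\Lambda$.
\end{lemma}
\begin{proof}
The surjections $Q\otimes P_j\to Q\otimes Y_j$ split because their targets are projective. Their sections induce a $\Lambda$-linear morphism from the right side to the left. It is surjective modulo $\mathrm{rad}(\Lambda)(Q\otimes G)=Q\otimes\mathrm{rad}(G)$, hence surjective. The two sides have equal length since $\dim_\CC\Lambda p_j=[G:Y_j]$.
\end{proof}

\begin{lemma}\label{lem:cut}
There is a constant $c\neq0$ such that $\pi_Q=c\sum_\alpha x_\alpha x^\alpha$ for every projective $Q\in\cD$, where $x_\alpha:\vac\to Q$ and $x^\alpha:Q\to\vac$ run over bases dual with respect to $t$. In particular, $t(\pi_Q)=c\dim\Hom_\cD(Q,\vac)$.
\end{lemma}
\begin{proof}
By \eqref{eq:a} and \eqref{eq:w},
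\[
\pi_Xa_X=a_X\big(\mu(w\otimes\Id_L)\otimes\Id_X\big)=m\otimes\pi_X.
\]
By naturality of $a$, the image $W$ of $\pi_X$ therefore satisfies $a_W=m\otimes\Id_W$. We claim that $W$ is a direct sum of copies of $\vac$.

Let $K$ be the kernel of a non-zero map $G\to\vac$. It is $\Lambda$-stable because $\Hom(G,\vac)$ is one-dimensional. Choose projectives $Q_j$ surjecting onto $p_jK$ and put $T=\bigoplus_jQ_j\otimes Y_j^*$, so that $T\otimes Y_j$ surjects onto $p_jK$. Lemma \ref{lem:decomp} gives a $\Lambda$-linear morphism $T\otimes G\to G$ with image $K$. It extends to a natural transformation $\eta_X:T\otimes X\to X$, and $\eta_\vac=0$. By (F2), $\eta_W=\eta_\vac\otimes\Id_W=0$. So every morphism $G\to W$ kills $K$, which proves the claim.

Consequently $\pi$ vanishes on $P_j$ for $Y_j\not\cong\vac$. On the projective cover of $\vac$, it lies in the one-dimensional space of endomorphisms factoring through $\vac$. This gives the formula for some $c\in\CC$. Lemmas \ref{lem:S} and \ref{lem:traces} give $t(\pi_S)=\FPdim(L)\tau(S)\neq0$, so $c\neq0$.
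\end{proof}

Now define $\Omega=\sum_jt(P_j^*)[Y_j]\in\Gr(\cD)$. The formula $\langle Q,[Y]\rangle=\dim\Hom_\cD(Q\otimes Y,\vac)$ pairs projective objects with $\Gr(\cD)$. By (F4), $\langle P_i^*,[Y_j]\rangle=\dim\Hom(Y_j,P_i)=\delta_{ij}$, so
\begin{equation}\label{eq:Omega}
\langle Q,\Omega\rangle=t(Q)
\end{equation}
for all projective $Q$. Then $\langle Q,[Y]\Omega\rangle=t(Q\otimes Y)=\dim(Y)\langle Q,\Omega\rangle$. It follows that $[Y]\Omega=\dim(Y)\Omega$, and so $\Omega^2=\dim(\Omega)\Omega$.

\begin{lemma}\label{lem:dim}
We have $\dim(\Omega)=c$.
\end{lemma}
\begin{proof}
Let $Q$ be projective. A natural transformation as in (F2) is determined by its value on $G$, so $(a_G\otimes\Id)(\Id_L\otimes\coev_G):L\to G\otimes G^*$ is injective. As $Q$ is injective, $\Id_Q\otimes\varepsilon$ extends to $Q\otimes G\otimes G^*$. Equivalently, some $\psi\in\End(Q\otimes G)$ satisfies
\begin{equation}\label{eq:psi}
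\ptr_G\big(\psi(\Id_Q\otimes a_G)\big)=\Id_Q\otimes\varepsilon.
\end{equation}
(Up to conventions, $\psi$ is a chromatic map in the sense of \cite{CGPV}.) Composing with $\Id_Q\otimes\iota$ gives $\ptr_G\psi=\Id_Q$, so $t(\psi)=t(Q)$. We now compute $t(\psi)$ in a second way.

The form $t'(y)=t(y^*)$ on $\Lambda$ is symmetric and non-degenerate; let $y_\alpha,y^\alpha$ be dual bases. Taking the partial trace over $G$ shows that the morphisms $(\Id\otimes y_\alpha)\coev_{G^*}$ and $\ev_G(\Id\otimes y^\alpha)$ are dual bases as in Lemma \ref{lem:cut} for $G^*\otimes G$. Put
\[
k=(\ev_{G^*}\otimes\Id_L)\big(\Id_G\otimes\sigma_{G^*}(w\otimes\Id_{G^*})\big):G\otimes G^*\to L.
\]
Then $\varepsilon k=\ev_{G^*}$ by \eqref{eq:w}, while \eqref{eq:a} and Lemma \ref{lem:cut} give
\[
a_G(k\otimes\Id_G)=(\ev_{G^*}\otimes\Id_G)(\Id_G\otimes\pi_{G^*\otimes G})=c\sum_\alpha y_\alpha\otimes\ev_G(\Id\otimes y^\alpha).
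\]
So composing \eqref{eq:psi} with $\Id_Q\otimes k$ yields $(\Id_Q\otimes\ev_{G^*})(H(c\psi)\otimes\Id_{G^*})=\Id_Q\otimes\ev_{G^*}$, where
\[
H(\xi)=\sum_\alpha(\Id_Q\otimes y^\alpha)\,\xi\,(\Id_Q\otimes y_\alpha)
\]
is Higman's averaging operator. Thus $H(c\psi)=\Id$.

Using Lemma \ref{lem:decomp}, define $\psi'=\bigoplus_j\psi_j\otimes\Id_{Q\otimes Y_j}$, where $\psi_j(x)=t'(x)p_j$ for $x\in\Lambda p_j$. Since $\sum_\alpha t'(y_\alpha x)y^\alpha=x$, we also have $H(\psi')=\Id$. The linear map $\psi_j$ has trace $t'(p_j)=t(P_j^*)$, so
\[
t(\psi')=\sum_jt(P_j^*)\,t(Q\otimes Y_j)=\dim(\Omega)\,t(Q).
\]
By cyclicity and the symmetry of $\sum_\alpha y_\alpha\otimes y^\alpha$,
\[
c\,t(Q)=t\big(c\psi H(\psi')\big)=t\big(H(c\psi)\psi'\big)=\dim(\Omega)\,t(Q).
\]
Now take $Q=S$, for which $t(S)=\tau(S)\neq0$.
\end{proof}

We can now finish the proof of Theorem \ref{thm:LR}.

\begin{proof}
By (F5) and Lemma \ref{lem:dim}, $e=c^{-1}\chi_\Omega$ is an idempotent in $\End_\cZ(L)$. Since $\chi_Y\iota=\dim(Y)\iota$, we have $e\iota=\iota$. By \eqref{eq:pi} and Lemma \ref{lem:cut}, $t(\pi_S^{\chi_Y})=t(\pi_{S\otimes Y})=c\langle S,[Y]\rangle$. Together with Lemmas \ref{lem:S} and \ref{lem:traces} and \eqref{eq:Omega}, this gives
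\[
\FPdim(eL)\,\tau(S)=\tau\big(h(L,e)_S\big)=t(\pi_S^e)=\langle S,\Omega\rangle=t(S)=\tau(S).
\]
So $\FPdim(eL)=1$. As $eL$ contains the image of $\iota$, it equals this image, and $e=\iota\varepsilon$ by (F3).

For projective $Q$, \eqref{eq:pi} now gives
\[
\Id_Q=\pi_Q^e=c^{-1}\sum_jt(P_j^*)\ptr_{Y_j}(\pi_{Q\otimes Y_j}).
\]
By Lemma \ref{lem:cut}, the $j$th term factors through a direct sum of copies of $Y_j^*$. Thus every projective object is a summand of a semisimple object, and $\cD$ is semisimple.
\end{proof}

\section{Commutative algebras in modular tensor categories}\label{sec:comm}

We prove Theorem \ref{thm:cat} by applying Theorem \ref{thm:LR} to the category $\cD=\cC_A$ of all $A$-modules in $\cC$.

\begin{proof}
Let $\varepsilon_A:A\to\vac$ be left inverse to the unit, and let $\mu_A$ be the multiplication. The pairing $\varepsilon_A\mu_A$ gives a non-zero $A$-module map $A\to A^*$. This is an isomorphism because $A$ is simple and both sides have the same length in $\cC$. Thus $A$ is a simple commutative Frobenius algebra, and $\cD$ is a finite tensor category by \cite{CMSY}.

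The category $\cD$ is pivotal (compare \cite{SY}). Indeed, $\varepsilon_A\mu_A$ is invariant under the pivotal rotation of $\cC$, since $A$ is commutative with trivial twist. View $\cD$ as a full monoidal subcategory of the $A$-bimodules. Composition with $\varepsilon_A$ then identifies $\Hom_\cD(Y_1\otimes_A\cdots\otimes_AY_n,A)$ with the morphisms $Y_1\otimes\cdots\otimes Y_n\to\vac$ that are $A$-balanced at all $n$ cyclically adjacent pairs of factors. Rotation in $\cC$ preserves this condition, and so defines a pivotal structure on $\cD$ by \cite[Proposition 5.7]{BD}.

Schauenburg's theorem \cite[Corollary 4.5]{Sc} identifies the center $\cZ$ of $\cD$ with the local $A$-modules in the center of $\cC$. The latter center is $\cC\boxtimes\cC^{\mathrm{rev}}$ by non-degeneracy \cite{Sh3}. So $\cZ\simeq\cC\boxtimes\cC_A^0$ as tensor categories, and the forgetful functor sends $M\boxtimes X$ to the $A$-module $M\otimes X$; see also \cite{SY}.

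Since $\cC_A^0$ is semisimple, $\cZ$ is a direct sum of copies of $\cC$ indexed by the simple local modules. We have
\[
\Hom_\cZ(M\boxtimes A,L)\cong\Hom_\cD(M\otimes A,A)\cong\Hom_\cC(M,A),
\]
so the component of $L$ indexed by $A$ is $A\boxtimes A$. It contains the unit object $\vac\boxtimes A$ as a direct summand. As $\Hom_\cZ(\vac,L)=\CC\iota$, the morphism $\iota$ splits, and $\cD$ is semisimple by Theorem \ref{thm:LR}.

Finally, let $P\to\vac$ be a projective cover in $\cC$. The $A$-module surjection $A\otimes P\to A$ splits, so $A$ is projective in $\cC$, and so is its summand $\vac$. Hence $\cC$ is semisimple \cite[Corollary 4.2.13]{EGNO}.
\end{proof}

\begin{exam}
Let $G$ be a finite group and $\Bbbk$ an algebraically closed field whose characteristic divides $|G|$. The adjoint algebra of $\mathrm{Rep}_\Bbbk G$ is $\Bbbk[G]$, with its natural grading and the conjugation action. Its unit splits and its local module category is that of vector spaces, but neither $\mathrm{Rep}_\Bbbk G$ nor its center is semisimple. So characteristic zero is needed in Theorems \ref{thm:cat} and \ref{thm:LR}.
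\end{exam}

\section{Associated varieties of finite-index subalgebras}\label{sec:var}

In this section $V\subseteq A$ is as in Theorem \ref{thm:variety}, with $A$ strongly finitely generated, and $\varepsilon_A:A\to V$ is a $V$-module projection. Fix a finite set $E\ni\vac$ of homogeneous vectors spanning $A$ modulo $C_1^V(A)$. The space
\[
\overline A=A/\mathrm{span}\{v_{-2}a\mid v\in V,\ a\in A\}
\]
is a graded $R_V$-module on which the class $\overline v$ acts by $v_{-1}$. It is generated by $E$, has $R_V$ as a direct summand, and has $R_A$ as a quotient. In particular, $R_A$ is a finite $R_V$-module.

We use two facts from \cite{Li}. A positive-energy vertex operator algebra $W$ is strongly finitely generated if and only if $R_W$ is finitely generated. Also, the associated graded space $\gr W$ of Li's filtration is a commutative algebra under the $(-1)$-product, generated by $R_W$ and its images under powers of the derivation $\partial$ induced by $L(-1)$.

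The first step is an analogue of the Artin--Tate lemma.

\begin{propo}\label{prop:fg}
$V$ is strongly finitely generated.
\end{propo}
\begin{proof}
Let $f(a,b)\in\overline A((t))$ be the image of $Y(a,t)b$. The iterate and commutator formulas give
\begin{equation}\label{eq:two}
\begin{aligned}
f(v_{-1}a,b)&=\overline vf(a,b)+\sum_{k\geq0}t^{-k-1}f(a,v_kb),\\
f(a,v_{-1}b)&=\overline vf(a,b)+\sum_{k\geq0}(-t)^{-k-1}f(v_ka,b).
\end{aligned}
\end{equation}
By induction on $\wt a+\wt b$, every $f(a,b)$ is an $R_V[t^{-1}]$-linear combination of the series $f_p=f(e,e')$, where $p=(e,e')\in E^2$. Put $w_p=\wt e+\wt e'$. Applying this to $f(L(-1)e,e')$ gives $df_p/dt=\sum_qM_{pq}f_q$, where $M_{pq}$ is a sum of terms $rt^{-k}$ with $r\in R_V$ and $\wt r+k=1+w_p-w_q$.

Choose a finitely generated graded subalgebra $R'\subseteq R_V$ containing all these $r$, and let $R'_+$ be its positive-weight part. The algebra $R_A$ is finitely generated and finite over $R_V$. So after enlarging $R'$, we may assume that $R_A/R'_+R_A$ is finite-dimensional.

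Write the weight $d$ component of $f_p$ as $c_{p,d}t^{d-w_p}$. Modulo $R'_+\overline A$, the differential equation becomes $(d-w_p)c_{p,d}\equiv\sum_qM^0_{pq}c_{q,d}$, for a scalar matrix $M^0$ independent of $d$. Hence $c_{p,d}\in R'_+\overline A$ for large $d$. Since \eqref{eq:two} involves no positive powers of $t$, there is an $n\geq1$ such that $a_{-k-1}b$ maps into $R'_+\overline A$ for all $a,b\in A$ and $k\geq n$.

It follows that $\dim\overline A/R'_+\overline A\leq\dim(\gr A)/J$, where $J$ is the ideal generated by the image of $R'_+$ and by $\partial^kR_A$ for $k\geq n$. The algebra $(\gr A)/J$ is finitely generated. Any character $\rho$ of it gives a homomorphism $R_A\to\CC[[t]]$, $x\mapsto\rho(e^{t\partial}x)$. The image is an algebra of polynomials of degree less than $n$, so it consists of constants. The resulting character of the finite-dimensional graded algebra $R_A/R'_+R_A$ vanishes in positive weight. Thus $\rho$ is unique, and $(\gr A)/J$ is finite-dimensional.

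By the graded Nakayama lemma, $\overline A$ is a finite $R'$-module. So is its summand $R_V$, which is therefore a finitely generated algebra.
\end{proof}

Now fix a point of $X_V$, that is, a character $\chi:R_V\to\CC$, and view it as a linear form on $V$. Then $\varphi=\chi\circ\varepsilon_A$ satisfies $\varphi(\vac)=1$ and
\[
\varphi(v_{-p}a)=\delta_{p,1}\chi(v)\varphi(a)\qquad(v\in V,\ a\in A,\ p\geq1).
\]
For a tuple $\ba=(a_1,\dots,a_n)$ of homogeneous vectors, let $\wt\ba$ be the total weight. Let $F_d(\ba;x)$ be the rational function obtained by applying $\varphi$ to the weight $d$ component of $Y(a_1,x_1)\cdots Y(a_n,x_n)\vac$ (see \cite{FHL}). It is homogeneous of degree $d-\wt\ba$ and has poles only on diagonals.

Insert $(z-x_i)^{-p}Y(v,z)$, with $v\in V$ homogeneous and $p\geq1$, and apply the residue theorem. This gives the Ward identity
\begin{equation}\label{eq:ward}
F_d(v_{-p}^{(i)}\ba;x)=\delta_{p,1}\chi(v)F_{d-\wt v}(\ba;x)-\sum_{j\neq i}\sum_{k\geq0}\binom{-p}{k}\frac{F_d(v_k^{(j)}\ba;x)}{(x_j-x_i)^{p+k}},
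\end{equation}
where the superscript indicates the entry on which a mode acts.

\begin{lemma}\label{lem:conv}
The series $F(\ba;x)=\sum_dF_d(\ba;x)$ converges locally uniformly on the set where the $x_i$ are distinct.
\end{lemma}
\begin{proof}
By \eqref{eq:ward} and induction on $\wt\ba$, the function $F_d(\ba;x)$ is a combination of the $F_{d-j}(\be;x)$ with $\be\in E^n$ and $0\leq j\leq\wt\ba$. The coefficients are independent of $d$ and regular off the diagonals. So it suffices to treat tuples $\be\in E^n$. Let $s_d$ be the maximum of all $|F_d(\be;x)|$ on a given compact set. Euler's identity
\[
(d-\wt\be)F_d(\be;x)=\sum_ix_iF_d(L(-1)^{(i)}\be;x)
\]
gives $ds_d\leq C\max_{0\leq j\leq j_0}s_{d-j}$ for constants $C$ and $j_0$. For $d>2C$, this implies $s_d\leq\frac12\max_{1\leq j\leq j_0}s_{d-j}$, so $\sum_ds_d<\infty$.
\end{proof}

Thus $F$ is holomorphic off the diagonals and satisfies \eqref{eq:ward} with the subscripts on $F$ deleted. Differentiation in $x_i$ corresponds to $L(-1)^{(i)}$. Cauchy's formula also transfers associativity from $F_d$ to $F$:
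\begin{equation}\label{eq:ope}
F(a,b,\ba;z+t,z,x)=\sum_kF(a_{-k-1}b,\ba;z,x)\,t^k\qquad\big(0<|t|<\min_j|x_j-z|\big).
\end{equation}

We will let the number of points grow. So we need to know that reducing to entries in $E$ costs only a power of that number. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:ward}
There is a constant $\kappa\geq0$ with the following property. For $x\in\CC^n$ with distinct entries, put
\[
\|F(x)\|_N=\max_{\be\in E^n}N^{-\kappa\wt\be}|F(\be;x)|.
\]
For each finite set $\Sigma\subset A$ of homogeneous vectors, there is a constant $C$ such that
\[
N^{-\kappa\wt\ba}|F(\ba;x)|\leq N^C\|F(x)\|_N
\]
whenever $N\geq C$, $n\leq N+1$, the distances $|x_i-x_j|$ for $i\neq j$ are at least $2$, and the entries of $\ba$ lie in $E$ except for at most three, which lie in $\Sigma$.
\end{lemma}

For a large integer $s$, set
\[
N=(2s+1)^2,\qquad\ell=\exp(s^{1/3}),\qquad\Gamma_j=\{\ell(p+q\sqrt{-1})\mid p,q\in\ZZ,\ |p|,|q|\leq j\}.
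\]
Regard $\Gamma=\Gamma_s$ as a configuration of $N$ points. Below, $C$ denotes constants independent of $s$, which may depend on finitely many fixed vectors. Note that $N^C/\ell\to0$ as $s\to\infty$. Since $F(\vac,\dots,\vac;\Gamma)=1$, we can define
\[
u(y)=\log\frac{\|F(y,\Gamma)\|_N}{\|F(\Gamma)\|_N},
\]
a subharmonic function on $\CC\setminus\Gamma$. We first bound $u$ near the points of $\Gamma$.

\begin{lemma}\label{lem:near}
There is a constant $C$ such that, for large $s$ and all $z\in\Gamma$, we have $u(z+t)\leq C\log N$ when $|t|=2$, and $u(z+t)\leq C\ell$ when $2\leq|t|\leq0.9\ell$.
\end{lemma}
\begin{proof}
Let $g(t)$ be the vector with components
\[
N^{-\kappa\wt\be}F(e,e',\be;z+t,z,\Gamma\setminus\{z\}),\qquad e,e'\in E,\quad\be\in E^{N-1},
\]
and let $|g(t)|$ be its maximum norm. Then $\|F(z+t,\Gamma)\|_N\leq|g(t)|$.

Suppose $2\leq|t|\leq0.9\ell$. To compute $g'(t)$, reduce the first two entries $L(-1)e$ and $e'$ to elements of $E$ by \eqref{eq:ward}, as in the proof of Proposition \ref{prop:fg}. Set aside every term in which a mode lands on one of the other $N-1$ entries. The remaining terms contribute at most $C|g(t)|$, since their coefficients are fixed polynomials in $t^{-1}$.

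Each component has at most $CN$ terms set aside. Their coefficients are $O(1/\ell)$, because the other points are at distance at least $0.1\ell$ from $z$ and $z+t$. Each has at most three entries outside $E$, drawn from a fixed finite set. By Lemma \ref{lem:ward}, they contribute at most $N^C\ell^{-1}|g(t)|$. So $|g'(t)|\leq C_0|g(t)|$ for large $s$, with $C_0$ independent of $s$ and $z$.

Put $M(r)=\max_{|t|=r}|g(t)|$. Gr\"onwall's inequality gives $M(r)\leq\exp(C_0r)M(2)$ for $2\leq r\leq0.9\ell$. By \eqref{eq:ope}, $g(t)=\sum_{k\geq-k_1}g_kt^k$ with $k_1$ fixed, and Cauchy's estimate gives $|g_k|\leq4^{-k}\exp(4C_0)M(2)$. Fix $k_2$ with $\exp(4C_0)\sum_{k>k_2}2^{-k}\leq\frac12$. Then
\[
M(2)\leq2\sum_{-k_1\leq k\leq k_2}2^k|g_k|.
\]
These finitely many $g_k$ are correlation functions on $\Gamma$ with fixed vectors $e_{-k-1}e'$ at $z$. Hence Lemma \ref{lem:ward} gives $M(2)\leq N^C\|F(\Gamma)\|_N$, and both bounds follow.
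\end{proof}

Near the middle of the grid, the first bound spreads over a distance comparable to $\ell$.

\begin{lemma}\label{lem:screen}
For large $s$, we have $u(y)\leq C\log N$ whenever $2\leq|y|\leq0.8\ell$.
\end{lemma}
\begin{proof}
Let $\beta=C\log N$ be the first bound in Lemma \ref{lem:near}. Let $U_j$ be the maximum of $\max(u-\beta,0)$ over the annuli $2\leq|y-z|\leq0.8\ell$ with $z\in\Gamma_j$. Then $U_s\leq C\ell$.

Take $z\in\Gamma_j$ with $j<s$. Each point of the circle $|y-z|=0.9\ell$ is within $\ell/\sqrt2<0.8\ell$ of $\Gamma_{j+1}$ and is at distance at least $0.1\ell$ from $\Gamma$. So $u-\beta\leq U_{j+1}$ on this circle, while $u-\beta\leq0$ on $|y-z|=2$. The maximum principle between the two circles gives
\[
U_j\leq\frac{\log(0.4\ell)}{\log(0.45\ell)}\,U_{j+1}\leq\Big(1-\frac1{10\log\ell}\Big)U_{j+1}.
\]
Therefore $U_0\leq C\exp(s^{1/3}-s^{2/3}/10)$, which tends to $0$.
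\end{proof}

We are ready to prove Theorem \ref{thm:variety}.

\begin{proof}
We have seen that $V$ is strongly finitely generated and that $R_A$ is finite over $R_V$. Suppose that the fiber of $X_A\to X_V$ over $\chi$ is empty. Then $(\ker\chi)R_A=R_A$, so $A$ is spanned by vectors of the forms
\begin{equation}\label{eq:span}
a_{-2}b\quad\text{and}\quad v_{-1}a-\chi(v)a\qquad(a,b\in A,\ v\in V\text{ homogeneous}).
\end{equation}
Consider the seminorms on $A$ given by
\[
|a|_s=\frac1{\|F(\Gamma)\|_N}\max_{\be\in E^{N-1}}N^{-\kappa\wt\be}\,|F(a,\be;0,\Gamma\setminus\{0\})|.
\]
By \eqref{eq:ward} and Lemma \ref{lem:ward}, $|v_{-1}a-\chi(v)a|_s\leq N^C/\ell$. The vector $a_{-2}b$ gives the coefficient of $t$ in \eqref{eq:ope}. So Cauchy's estimate on $|t|=0.8\ell$, with Lemmas \ref{lem:ward} and \ref{lem:screen}, gives $|a_{-2}b|_s\leq N^C/\ell$.

Each $e\in E$ is a finite combination of the vectors \eqref{eq:span}, so $|e|_s\to0$ as $s\to\infty$. But $\max_{e\in E}|e|_s\geq1$ by the definition of $\|F(\Gamma)\|_N$. This contradiction proves surjectivity.

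If $A$ is $C_2$-cofinite, then it is strongly finitely generated and $X_A$ is a point. So $X_V$ is a point, and the finitely generated algebra $R_V$ is finite-dimensional.
\end{proof}

\begin{exam}
Arakawa, van Ekeren, and Moreau \cite{AvEM} conjectured that finite extensions of vertex algebras induce dominant morphisms of associated varieties. Let $V$ be a simple affine vertex operator algebra, and let $A$ be a positive-energy conformal extension that is a finite direct sum of simple $V$-modules. By the Poincar\'e--Birkhoff--Witt theorem, $A$ is $C_1$-cofinite over $V$ and strongly finitely generated. So Theorem \ref{thm:variety} confirms the conjecture in this case.
\end{exam}

\section{Applications to rationality}\label{sec:app}

Theorem \ref{thm:main} now follows by combining the two parts.

\begin{proof}
If $V$ is simple, then the invariant form of $A$, being non-zero on the vacuum, is non-degenerate on $V$. So $A=V\oplus V^\perp$. Conversely, if $V$ is a direct summand of $A$, then $V$ is simple and self-contragredient; this part of the proof of \cite[Theorem 1.2(2)]{McR1} uses no other hypothesis on $V$. Thus (2) and (3) are equivalent.

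If $V$ is strongly rational, then $A$ is a finite direct sum of simple $V$-modules. These are $C_2$-cofinite \cite[Proposition 5.2]{ABD}, hence $C_1$-cofinite. So (1) implies (2).

Assume (3). Then $V$ is $C_2$-cofinite by Theorem \ref{thm:variety}. The module category $\cC$ of a simple, self-contragredient, positive-energy, $C_2$-cofinite vertex operator algebra is a modular tensor category \cite[Theorem 1.3]{McR3}. By \cite[Theorems 3.2 and 3.4]{HKL}, $A$ is a commutative algebra in $\cC$, and $\cC_A^0$ is the category of grading-restricted generalized $A$-modules. This category is semisimple, the algebra $A$ is simple, and its twist $e^{2\pi iL(0)}$ is trivial. Hence $\cC$ is semisimple by Theorem \ref{thm:cat}.

For positive-energy $C_2$-cofinite $V$, semisimplicity of $\cC$ implies rationality \cite[Lemma 3.6 and Proposition 3.7]{CM}. This proves (1). Finally, (1) implies $\dim_\cC A\neq0$ by the necessity statement in \cite[Theorem 1.2(2)]{McR1}.
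\end{proof}

In \cite{McR2}, the coset rationality problem was reduced to $C_2$-cofiniteness of the coset. Theorem \ref{thm:main} reduces it further.

\begin{corol}\label{cor:coset}
Let $A$ be strongly rational, and let $U\subseteq A$ be a strongly rational subalgebra whose conformal vector $\omega_U\in A_{(2)}$ satisfies $L(1)\omega_U=0$. Then the commutant $V$ of $U$ is strongly rational if and only if $A$ is $C_1$-cofinite over $U\otimes V$.
\end{corol}
\begin{proof}
Every weak $U$-module is semisimple \cite{ABD}, and the conformal subalgebra $U\otimes V$ is the $U$-isotypic component of $A$. So it is a direct summand, and Theorem \ref{thm:main} applies to it. Moreover, $U\otimes V$ is strongly rational exactly when $V$ is. Indeed, $R_{U\otimes V}=R_U\otimes R_V$, and every $U\otimes V$-module has the form $\bigoplus_iU_i\otimes W_i$, where the $U_i$ are the simple $U$-modules and the $W_i$ are $V$-modules.
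\end{proof}

We end with the limits of these results. Some finiteness condition is needed in Theorem \ref{thm:main}: the Heisenberg subalgebra of a lattice vertex operator algebra is simple and conformal, but not rational. We do not know whether $C_1$-cofiniteness can be replaced by finite length of $A$ as a $V$-module. We have also not shown that the condition in Corollary \ref{cor:coset} always holds, so the coset rationality problem is not settled here. Finally, Theorem \ref{thm:cat} requires $\cC$ to be modular, whereas \cite[Theorem 1.1(2)]{McR1} covers any rigid $\cC$ once the index is known to be non-zero.

\appendix

\section{Detailed estimates for Lemma \ref{lem:ward}}\label{app}

By Proposition \ref{prop:fg}, $V$ has a finite set $\cG$ of homogeneous strong generators of positive weight. Let $\gamma\geq1$ be an integer bounding the weights in $\cG\cup E$. A \emph{word} is an expression
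\[
w=v^1_{n_1}\cdots v^r_{n_r}e,\qquad r\geq0,\quad v^i\in\cG,\quad n_i\in\ZZ,\quad e\in E.
\]
Each suffix of $w$ has a formal conformal weight. We discard words having a suffix of negative weight, since they represent $0$. The \emph{height} of $w$ is the largest weight of a suffix. Set
\[
\deg w=\wt e+\sum_i\wt v^i,\qquad\cost w=2\gamma\deg w+\#\{i\mid n_i<0\}.
\]
For a tuple of words, we add the costs and take the maximum of the heights.

We recall how modes of composite fields expand. A homogeneous $u\in V$ is a combination of vectors $v^1_{-m_1}\cdots v^r_{-m_r}\vac$ with $v^i\in\cG$, $m_i\geq1$, and $\sum_i\wt v^i\leq\wt u$. A mode of such a vector is a sum of products of modes $v^i_{k_i}$, with coefficients $\prod_i\binom{-k_i-1}{m_i-1}$. In each product the negative modes stand to the left of the non-negative ones. By induction on weight, using $A=\mathrm{span}\,E+C_1^V(A)$, every homogeneous $a\in A$ is thus a finite combination of words of weight $\wt a$ and degree at most $\wt a$.

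\begin{lemma}\label{lem:step}
There are constants $C_1,C_2$ with the following property. Let $x\in\CC^n$ have mutual distances at least $2$, and let $\bw\notin E^n$ be a tuple of words. Suppose that $H\geq2$ bounds $n$ and the cost and height of $\bw$. Then $F(\bw;x)=\sum_{\bw'}c_{\bw'}F(\bw';x)$, where $\sum|c_{\bw'}|\leq H^{C_1}$, each $\bw'$ has smaller cost than $\bw$, and its height exceeds that of $\bw$ by at most $C_2$.
\end{lemma}
\begin{proof}
First suppose that $\bw$ contains no negative mode. Then some word ends in $v_ke$ with $k\geq0$. Only finitely many such vectors are non-zero. Replace $v_ke$ by a fixed combination of words of degree at most $\wt v+\wt e-1$. The degree drops, and fewer than $2\gamma$ negative modes are introduced, so the cost drops. The coefficients and the weights of the new suffixes are bounded by constants.

Otherwise, choose a word containing a negative mode, and move its leftmost negative mode $v_{-p}$ to the front. This takes at most $H$ transpositions. Since $v_{-p}$ raises weight, none of them increases the height. Each produces a commutator
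\[
[v'_k,v_{-p}]=\sum_{0\leq i<2\gamma}\binom ki(v'_iv)_{k-p-i},
\]
which we expand as described above. In each resulting word, the degree drops and fewer than $2\gamma$ new letters occur, so the cost drops. The new non-negative modes act first, and each raises weight by less than $\gamma$. The new negative modes then raise the weight to that of an old suffix. So the height grows by at most $2\gamma^2$. All mode indices are therefore $O(H)$, and the number of terms and their coefficients are bounded by a fixed power of $H$.

To the term with $v_{-p}$ in front, apply \eqref{eq:ward}. This either deletes $v_{-p}$ or replaces it by a non-negative mode $v_k$ at the front of another word. In both cases the cost drops and the height grows by less than $\gamma$. The absolute values of the coefficients sum to at most
\[
|\chi(v)|+(n-1)\sum_{k\geq0}\binom{p+k-1}{k}2^{-p-k}=|\chi(v)|+n-1.\qedhere
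\]
\end{proof}

We can now prove Lemma \ref{lem:ward}.

\begin{proof}
Put $B=N^{2C_1}$ and $\kappa=4\gamma C_1$, so that $B^{\cost\be}=N^{\kappa\wt\be}$ for $\be\in E^n$. Expand the entries of $\ba$ that lie in $\Sigma$ into words. This gives boundedly many tuples $\bw$, with bounded coefficients and heights, and with $\cost\bw\leq2\gamma\wt\ba+C=O(N)$.

Apply Lemma \ref{lem:step} repeatedly. Every chain of reductions has $O(N)$ steps, so all tuples that occur have cost and height $O(N)$. For large $N$, we may therefore take $H=N^2$ at every step. Induction on cost then gives
\[
|F(\bw;x)|\leq B^{\cost\bw}\,\|F(x)\|_N
\]
for all these tuples. Summing over the initial tuples yields $|F(\ba;x)|\leq N^{\kappa\wt\ba+C}\|F(x)\|_N$.
\end{proof}

\end{document}
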